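\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.7cm,right=2.7cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Four closed Reeb orbits in $T^*S^3$]{Four closed Reeb orbits on nearly round hypersurfaces in $T^*S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Closed Reeb orbits, closed geodesics, Anosov conjecture, local homology, Smith inequality}
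\subjclass[2020]{37J46, 37J55, 53C22, 58E05}

\begin{document}

\begin{abstract}
We prove that every smooth fiberwise star-shaped hypersurface in $T^*S^3$ sufficiently close to the round unit cotangent bundle has at least four simple closed Reeb orbits. No non-degeneracy or symmetry is assumed. Thus Anosov's conjecture on closed Finsler geodesics holds in a full neighborhood of the round three-sphere.

The bound is attained by the Katok--Ziller metrics. It exceeds the Lusternik--Schnirelmann bound three, which is optimal if only orbits of bounded period are counted.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background and main results}
A contact form $\alpha$ on a manifold $M$ determines a vector field $R_\alpha$ through the equations $\iota_{R_\alpha}d\alpha=0$ and $\alpha(R_\alpha)=1$. Its periodic orbits are the \textit{closed Reeb orbits}. Such an orbit is \textit{simple} if it is not an iterate of a shorter one, and simple orbits with the same image are identified.

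We consider closed fiberwise star-shaped hypersurfaces $M\subset T^*S^n$, with $\alpha$ the restriction of the Liouville form. When the fibers of $M$ are strongly convex, the Reeb flow is the geodesic flow of a Finsler metric. The Katok--Ziller metrics \cite{Z83} have only $2\lfloor\frac{n+1}{2}\rfloor$ prime closed geodesics. Anosov's conjecture \cite{A75} says that no Finsler metric on $S^n$ has fewer, and the same is expected for every $M$; see \cite{DQX26}.

The case $n=2$ of Anosov's conjecture is a theorem of Bangert and Long \cite{BL10}. For non-degenerate flows, the conjectured bound was obtained by Wang under curvature pinching \cite{W12}, by Abreu and Macarini under dynamical convexity \cite{AM17}, and by Duan and Qi on $S^3$ when no prime closed geodesic has index zero \cite{DQ23}.

Less is known when degenerate orbits are allowed. For dynamically convex hypersurfaces, Duan, Qi and Xie \cite{DQX26} found $\lfloor\frac{n+1}{2}\rfloor$ orbits, improving on Ginzburg and G\"urel \cite{GG20}. For pinched Finsler metrics there are three closed geodesics if $n\geq3$ \cite{D15}, and $\frac n2+1$ if $n\geq4$ is even \cite{DD26}. Under stronger pinching there are $n$ if $n\geq4$ \cite{DX24}.

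None of the bounds in the degenerate case exceeds $n$, whereas for odd $n$ the conjecture asks for $n+1$. This gap is already present next to the round metric; cf.\ \cite{Z83}. The oriented great circles of $S^3$ form the manifold $S^2\times S^2$, and the short closed orbits of a perturbation correspond to the critical points of a function on it. A Morse function has at least four critical points, but there is a smooth function $h$ with only three \cite{T68}. The perturbation by $\lambda h$ has three short simple closed orbits, and the periods of all others tend to infinity as $\lambda\to0$. Hence a fourth orbit cannot be found by bifurcation from the great circles.

We show that it nevertheless always exists. Scale the round $S^3$ so that its great circles have length one. Let $Y$ be its unit cotangent bundle and $\alpha_0$ the Liouville form on $Y$. Every fiberwise star-shaped hypersurface has the form
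\[
M_f=\{f(y)\,y\mid y\in Y\}
\]
with $f:Y\to(0,\infty)$, and radial projection identifies its contact form with $f\alpha_0$. We always take $f$ smooth.

\begin{thm}\label{four}
There is $\varepsilon_0>0$ such that $M_f$ has at least four simple closed Reeb orbits whenever $\|f-1\|_{C^{400}}<\varepsilon_0$. In particular, every Finsler metric on $S^3$ in a $C^\infty$-neighborhood of the round metric has at least four prime closed geodesics.
\end{thm}

\begin{rem}
(i) Katok--Ziller metrics with exactly four prime closed geodesics occur arbitrarily close to the round metric, so the bound is sharp. To our knowledge, this is the first proof of the conjectured bound in a neighborhood of a round sphere of odd dimension $n\geq3$. We have not tried to lower the number of derivatives.

(ii) Moser's regularization \cite{M70} identifies a negative energy level of the spatial Kepler problem with $Y$. Perturbing the problem by $\lambda$ times smooth electric and magnetic potentials changes the regularized level by a $C^\infty$-small amount as $\lambda\to0$. For small $\lambda$, Theorem~\ref{four} therefore gives four periodic orbits, collision orbits included, where averaging and category give three.
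\end{rem}

In a much larger neighborhood, a counterexample has to satisfy an exact relation and an arithmetic condition.

\begin{thm}\label{arith}
There is $\varepsilon_1>0$ with the following property. Suppose that $\|f-1\|_{C^4}<\varepsilon_1$ and that $M_f$ has fewer than four simple closed Reeb orbits. Then it has exactly three, their periods are
\[
\frac{L}{1+a},\qquad L,\qquad \frac{L}{1-a}
\]
for some $L,a>0$, and $a$ is neither rational nor a Liouville number.
\end{thm}

\begin{rem}
Both theorems are local. We do not prove the conjecture for all dynamically convex hypersurfaces, nor for odd $n\geq5$. The proof uses $n=3$ in an essential way: the ratios of the periods depend on the single number $a$, and the return maps are four-dimensional.
\end{rem}

\subsection{Outline of the proofs}
Suppose there are only three simple closed orbits. By the endpoint property of local homology, the middle one, $c_0$, has local homology of rank two. This forces its Floquet multipliers to be real. We scale its period to one.

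A Smith inequality for large primes locates the critical values of all homology classes of the free loop space. The periods then have the form in Theorem~\ref{arith}, and two particular critical values are close to an integer $m$ whenever $ma$ is close to an integer. Smith theory was applied to systems with finitely many periodic orbits by Shelukhin \cite{S22} and by \c{C}ineli, Ginzburg and G\"urel \cite{CGG24}. For closed geodesics, a sublevel set is compared with its double in \cite{O26,CDZ26}.

We draw two consequences at such a time $m$. First, every small ball contains a point which almost returns at time $m$. This is a quantitative counterpart of the spectral characterizations of periodic flows in \cite{MS18,GGM19}, and its proof cuts paths as in \cite{GH09}. Second, a gradient line of small energy joins $c_0^m$ to an iterate of another orbit. The use of such lines to produce almost periodic motion goes back to \cite{GG14,Br15,GG18}.

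We then study the set of almost closed short orbits connected to $c_0$. By the first consequence, no rotation can appear in the linearized return map along this set. Without rotation, a gradient line of small energy cannot leave it, which contradicts the second consequence. All losses in this argument are polynomial. For $m\approx1/a$, interpolation reduces them to a small power of $1/a$, and this gives Theorem~\ref{four}.

The three orbits are described in Section~\ref{sec:local} and the critical values in Section~\ref{sec:smith}. The two consequences are derived in Section~\ref{sec:almost}, and both theorems are proved in Section~\ref{sec:proofs}.

\section{Local homology of the short orbits}\label{sec:local}

From now on $M=M_f$, and we assume:
\begin{equation}\tag{H}\label{H}
\text{$\|f-1\|_{C^4}$ is sufficiently small, and $M$ has at most three simple closed orbits.}
\end{equation}
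The letter $C$ denotes positive constants which depend neither on $f$ nor on the integer $m$ introduced later.

\subsection{Normal form}
The Reeb field $R_0$ of $\alpha_0$ generates a free circle action on $Y$ with quotient $S^2\times S^2$.

\begin{thm}\label{normal}
\textnormal{(\cite[Theorem~2 and Proposition~1]{AB23})}
If $\alpha$ is $C^2$-close to $\alpha_0$, there is a diffeomorphism $u$ of $Y$ such that
\[
\beta:=u^*\alpha=S\alpha_0+\eta+dg.
\]
Here $S$ is a circle-invariant function, $\iota_{R_0}\eta=0$, and $\iota_{R_0}d\eta=\mathcal F[dS]$ for an endomorphism $\mathcal F$ of $T^*Y$. As $\alpha\to\alpha_0$ in $C^{k+2}$, we have $(u,S,g)\to(\mathrm{id},1,0)$ in $C^{k+1}$ and $\eta,d\eta,\mathcal F\to0$ in $C^k$. Each critical circle of $S$ is a closed Reeb orbit of $\beta$, and its period is the value of $S$ on it.
\end{thm}

A function on $S^2\times S^2$ has at least three critical points. By \eqref{H}, there are exactly three simple closed orbits, and their periods are the critical values of $S$.

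The field $X=\beta(R_0)R_\beta$ has the same flow lines as $R_\beta$. The difference $R_0-X$ lies in $\ker\beta$ and satisfies $\iota_{R_0-X}d\beta=-dS+\mathcal F[dS]$. Hence
\begin{equation}\label{X}
\|X-R_0\|_{C^0}\leq C\|dS\|_{C^0}.
\end{equation}
We put $\delta=\|X-R_0\|_{C^2}$, which is small by \eqref{H}.

\subsection{Local homology and index iteration}
By \eqref{H}, $M$ is the unit cotangent bundle of a Finsler metric $F$. Let $d$ be its distance and $\phi^t$ its geodesic flow on $M$. For an $H^1$ path $\gamma:[0,1]\to S^3$, put
\[
\ell(\gamma)=\Big(\int_0^1F(\dot\gamma)^2\,dt\Big)^{1/2}.
\]
Let $\Lambda$ be the free loop space and $\Lambda^s=\{\ell<s\}$. We call $s>0$ \textit{regular} if it is not the length of a closed geodesic.

Let $c$ be a simple closed orbit and $\gamma=c^k$. We write $\ind(\gamma)$, $\nu(\gamma)$ and $\hat\mu(\gamma)=k\hat\mu(c)$ for its index, nullity and mean index. For a field $\K$, let $N_*(\gamma)$ be the local homology of $\ell$ on a slice transverse to $S^1\gamma$, and let
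\[
C_*(\gamma)=H_*(\Lambda^{\ell(\gamma)}\cup S^1\gamma,\Lambda^{\ell(\gamma)};\K).
\]
The iterate is \textit{admissible} if $\nu(c^k)=\nu(c)$. We use the following standard facts; see \cite{GM69,R92,C93,BL10} for (a)--(c), and \cite{L02} for the index bounds and (d).

\begin{itemize}
\item[(a)] $N_*(\gamma)$ is supported in $[\ind(\gamma),\ind(\gamma)+\nu(\gamma)]\subset[\hat\mu(\gamma)-2,\hat\mu(\gamma)+2]$. If it is nonzero at an end of the first interval, then its total dimension is one. This is the \textit{endpoint property}, whose Floer-theoretic form is \cite[Theorem~1.1]{DQX26}.

\item[(b)] $C_*(\gamma)$ is computed from the $\Z_k$-action on $N_*(\gamma)$ by the Wang sequence. Its Euler characteristic is zero, and $\dim C_j\leq\dim N_j+\dim N_{j-1}$, with equality if the action is trivial. The $S^1$-equivariant local homology is $N_*(\gamma)^{\Z_k}$ if $k$ is invertible in $\K$.

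\item[(c)] If $c^k$ is admissible, then $N_*(c^k)$ is $N_*(c)$ shifted by $i=\ind(c^k)-\ind(c)$, and the generator of $\Z_k$ acts by $(-1)^i$.

\item[(d)] Bott's function $I_c:S^1\to\Z$ satisfies $I_c(\bar\omega)=I_c(\omega)$ and $\ind(c^k)=\sum_{\omega^k=1}I_c(\omega)$, and its mean is $\hat\mu(c)$. It is locally constant away from the \textit{multipliers} of $c$, that is, the eigenvalues of the linearized return map. Its one-sided limits at a non-real multiplier differ by at most the algebraic multiplicity, and by exactly one if the multiplier is simple.
\end{itemize}

Each of the three simple orbits is close to a great circle. So its multipliers are close to $1$, and
\begin{equation}\label{round}
2\leq\ind(c)\leq\ind(c)+\nu(c)\leq6,\qquad I_c(-1)=4.
\end{equation}
In particular, the shift in (c) is even. Let $\theta(c)\geq0$ be the largest argument of a multiplier on the unit circle, or zero if there is none. By (d), $|I_c-4|\leq2$ almost everywhere, and $I_c=4$ where $|\arg\omega|>\theta(c)$. Thus
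\begin{equation}\label{angle}
|\hat\mu(c)-4|\leq\tfrac2\pi\,\theta(c).
\end{equation}

\subsection{The three orbits}

\begin{pro}\label{three}
The simple orbits can be labeled $c_-,c_0,c_+$ so that, over every field, their local homologies $N_*$ are $\K$, $\K^2$, $\K$, concentrated in degrees $2$, $4$, $6$, respectively. Moreover:
\begin{itemize}
\item[(i)] $c_0$ is degenerate, its multipliers are real and positive, and $N_*(c_0^k)$ is $\K^2$ in degree $4k$;
\item[(ii)] no simple orbit is non-degenerate and has a multiplier off the unit circle.
\end{itemize}
\end{pro}

\begin{proof}
Comparison with the sublevel sets of the round metric gives
\[
H^{S^1}_*(\Lambda^{3/2},\Lambda^{1/2};\K)\cong H_{*-2}(S^2\times S^2;\K).
\]
The only critical circles in this range are the three simple orbits. So one of them, $c_-$, has $N_2\neq0$, and one, $c_+$, has $N_6\neq0$. By \eqref{round} and (a), each has local homology of dimension one. The third orbit $c_0$ must have $N_4\neq0$, and hence $N_2=N_6=0$ by (a).

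In the spectral sequence of the filtration by $\ell$, a nonzero differential joins different orbits. The generators of $c_\pm$ are the only ones in their degrees, so they survive. Hence all differentials vanish, which gives the first assertion. The labeling is independent of $\K$ by the universal coefficient theorem.

(i) By (a), $\ind(c_0)<4<\ind(c_0)+\nu(c_0)$, so $\nu(c_0)\geq2$. Suppose that the other two multipliers are not real. Then $\nu(c_0)=2$, $\ind(c_0)=3$, and the linearized return map is the sum of the identity of a plane and a rotation. The identity of a plane has splitting number one \cite[Section~9.1]{L02}, so $I_{c_0}=4$ next to $1$. By (d), $I_{c_0}(-1)=4\pm1$, contrary to \eqref{round}. Thus $I_{c_0}=4$ on $S^1\setminus\{1\}$ and all iterates are admissible. Now apply (c).

(ii) A non-degenerate simple orbit $c$ is one of $c_\pm$, so $|I_c(1)-I_c(-1)|=2$. By (d), all four of its multipliers lie on the unit circle.
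\end{proof}

We multiply $f$ by a constant close to one so that $c_0$ has period $1$, and denote the periods of $c_\pm$ by $L_\pm$.

\section{Critical values and the Smith inequality}\label{sec:smith}

\subsection{Homology of the free loop space}
Since $\Lambda\simeq S^3\times\Omega S^3$, its integral cohomology has the basis $e_2^j/j!$, $e_3e_2^j/j!$, where $j\geq0$ and $\deg e_i=i$. Denote the dual basis by
\[
A_j\in H_{2j}(\Lambda),\qquad B_j\in H_{2j+3}(\Lambda).
\]
The circle action defines a derivation $\Delta$ of cohomology with $\Delta e_3=\pm e_2$ and $\Delta e_2=0$. The dual operator satisfies
\begin{equation}\label{BV}
\Delta A_j=\pm jB_{j-1}.
\end{equation}
We also recall from \cite{R89} that, for $j\geq4$, the dimension of $H_j^{S^1}(\Lambda,S^3;\Q)$ is $2$ if $j$ is even and $0$ if $j$ is odd.

For a rational homology class $z$, let $\kappa(z)$ be the infimum of all $s$ such that $z$ comes from $\Lambda^s$. The critical set at a positive level is a finite union of circles, near which $e_2$ and $e_3$ vanish. Lusternik--Schnirelmann theory therefore gives
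\begin{equation}\label{LS}
\kappa(A_{j-1})<\kappa(A_j)<\kappa(B_j),\qquad \kappa(B_{j-1})<\kappa(B_j)\qquad(j\geq1).
\end{equation}
By (b), $\Lambda^s$ has Euler characteristic zero for every regular $s$.

\subsection{Clean levels}
We have no information on non-admissible iterates, but they are rare. Call an integer $k\geq10$ \textit{clean} if no non-admissible iterate has mean index in $[4k-20,4k+20]$. A multiplier different from $1$ which is a root of unity has order at least $200$, since it is close to $1$. So the mean indices in question lie in at most six arithmetic progressions of difference at least $600$. It follows that any $100$ consecutive integers $\geq10$ include a clean one.

For clean $k$, let $k^+\in(k,k+\frac12)$ be such that $(k,k^+]$ contains no critical value.

\begin{pro}\label{clean}
\textup{(i)} We have $\hat\mu(c_\pm)=4L_\pm$ and $L_-<1<L_+$.

\textup{(ii)} Let $k$ be clean. Over every field, the image of $H_*(\Lambda^{k^+})\to H_*(\Lambda)$ is spanned by $A_0,\dots,A_{2k},B_0,\dots,B_{2k-1}$. The kernel is one-dimensional and lies in degree $4k+1$.
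\end{pro}

\begin{proof}
Let $k$ be clean. An iterate with $N_j\neq0$ for some $|j-4k|\leq10$ is admissible. Its local homology is therefore concentrated in one even degree, independent of the field, and the cyclic group acts trivially on it. By the equivariant Morse inequalities, the total rank is $2$ in each even degree $j$ with $|j-4k|\leq8$. The degrees divisible by four are exhausted by iterates of $c_0$. Each of the degrees $4k\pm2$ thus contains exactly two iterates of the orbits $c_\pm$. We claim that
\begin{equation}\label{between}
\begin{gathered}
\text{the two iterates in degree $4k+2$ have length in $(k,k+1)$,}\\
\text{and the two in degree $4k-2$ have length in $(k-1,k)$.}
\end{gathered}
\end{equation}

Consider the barcode of $s\mapsto H_*(\Lambda^s;\Q)$. It has exactly one infinite bar in each degree $\geq2$. Every generator of a group $C_j(\gamma)$ either starts a bar of degree $j$ or ends one of degree $j-1$, at the level $\ell(\gamma)$. Each of the degrees $4k,\dots,4k+5$ has two such generators. Those in degrees $4k$ and $4k+1$ are at level $k$, and those in degrees $4k+4$ and $4k+5$ are at level $k+1$.

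Bars have positive length, so both generators of degree $4k+1$ start bars. One of these is finite and ends at a generator of degree $4k+2$, above the level $k$. The other generator of degree $4k+2$ starts the infinite bar, at the level $\kappa(A_{2k+1})>\kappa(A_{2k})=k$. Similarly, no generator of degree $4k+4$ starts a finite bar. So one of them ends a bar of degree $4k+3$, which starts below $k+1$. The other generator of degree $4k+3$ is at the level $\kappa(B_{2k})<\kappa(B_{2k+1})=k+1$. The same argument applies with $k-1$ in place of $k$, and \eqref{between} follows.

(i) Choose $j$ with $|j\hat\mu(c_+)-4k|\leq5/2$. Then $c_+^j$ lies in degree $4k\pm2$, so $0<|jL_+-k|<1$. Letting $k\to\infty$ gives $\hat\mu(c_+)=4L_+$ and $L_+\neq1$. By (a), $\hat\mu(c_+)\geq4$, so $L_+>1$. The argument for $c_-$ is the same.

(ii) By (i) and (a), an iterate $\gamma$ has $N_j(\gamma)=0$ unless $|j-4\ell(\gamma)|\leq2$. Combining this with the description above, we find that iterates of length at most $k$ have $N_j=0$ for $j>4k$, and that longer iterates have $N_j=0$ for $j<4k+2$. Hence $H_j(\Lambda^{k^+})=0$ for $j>4k+1$, and $H_j(\Lambda,\Lambda^{k^+})=0$ for $j\leq4k+1$. This determines the image and shows that the kernel lies in degree $4k+1$. Its dimension is one because the Euler characteristic vanishes.
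\end{proof}

\subsection{The Smith inequality}
The next proposition carries information from clean levels to all levels.

\begin{pro}\label{smith}
For regular values $0<s<s'$,
\begin{align}
\dim H_*(\Lambda^s;\Q)&\leq2\lfloor2s\rfloor+2,\label{S1}\\
\dim H_*(\Lambda^{s'},\Lambda^s;\Q)&\leq2\big(\lfloor2s'\rfloor-\lfloor2s\rfloor\big)+2.\label{S2}
\end{align}
Consequently, for every $j\geq1$,
\begin{equation}\label{half}
\kappa(B_{j-1})\leq j/2\leq\kappa(A_j).
\end{equation}
\end{pro}

\begin{proof}
Let $p$ be an odd prime, and let $Z$ be a regular sublevel set or a pair of such sets. By means of broken geodesics, $Z$ has the $\Z_p$-homotopy type of a finite complex or pair. The group $\Z_p\subset S^1$ acts trivially on its cohomology. Comparison with the Borel spectral sequence for $S^1$ shows that the differential $d_2$ in the Borel spectral sequence for $\Z_p$ is $\Delta$ times a generator of $H^2(B\Z_p;\F_p)$. Counting dimensions on the third page in a large degree and applying the localization theorem \cite[Chapter~VII]{B72}, we obtain
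\begin{equation}\label{loc}
\dim H_*(Z^{\Z_p};\F_p)\leq\dim H_*(Z;\F_p)-2\rank\Delta.
\end{equation}
The fixed set in $\Lambda^t$ is homeomorphic to $\Lambda^{t/p}$.

Let $k<k'$ be clean. By Proposition~\ref{clean}(ii), the total Betti number of $\Lambda^{k^+}$ is $4k+2$, and that of $(\Lambda^{(k')^+},\Lambda^{k^+})$ is $4(k'-k)+2$. By \eqref{BV}, the rank of $\Delta$ over $\F_p$ is at least the number of integers prime to $p$ in $(0,2k]$ in the first case, and in $(2k,2k']$ in the second. The right-hand sides of \eqref{loc} are thus at most
\[
2\lfloor2k/p\rfloor+2\qquad\text{and}\qquad2\big(\lfloor2k'/p\rfloor-\lfloor2k/p\rfloor\big)+2.
\]
Choose $k\in[ps,ps+101]$ and $k'\in[ps',ps'+101]$. For large $p$, the fixed sets are homotopy equivalent to $\Lambda^s$ and $(\Lambda^{s'},\Lambda^s)$, and the integer parts are $\lfloor2s\rfloor$ and $\lfloor2s'\rfloor$. Rational Betti numbers do not exceed those over $\F_p$, so \eqref{S1} and \eqref{S2} follow.

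In both inequalities, the even and odd parts of the homology have equal dimension. If $s>\kappa(A_j)$, then $A_0,\dots,A_j$ come from $\Lambda^s$, and \eqref{S1} gives $j\leq2s$. So $\kappa(A_j)\geq j/2$.

Suppose that $j/2<s<\kappa(B_{j-1})$ for a regular $s$, and let $k$ be clean and large. The odd homology of $\Lambda^{k^+}$ has dimension $2k+1$. By \eqref{LS} and Proposition~\ref{clean}(ii), the part coming from $\Lambda^s$ has dimension at most $j-1$. So the odd homology of $(\Lambda^{k^+},\Lambda^s)$ has dimension at least $2k-j+2$, whereas \eqref{S2} allows at most $2k-j+1$. This proves \eqref{half}.
\end{proof}

Write $\|t\|=\dist(t,\Z)$ for $t\in\R$.

\begin{pro}\label{periods}
There is an irrational $a>0$ with $L_\pm=1/(1\mp a)$. If $m\geq1$ is an integer and $\epsilon=\|ma\|\leq2/5$, then all critical values in $[m-\frac12,m+\frac12]$ are within $2\epsilon$ of $m$, and
\begin{equation}\label{gap}
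m-2\epsilon\leq\kappa(A_{2m-1})<m<\kappa(B_{2m})\leq m+2\epsilon.
\end{equation}
\end{pro}

\begin{proof}
Write $L_\pm=1/(1\mp a_\pm)$, where $0<a_\pm<1/100$. By \eqref{LS} and \eqref{half},
\[
m-\tfrac12\leq\kappa(A_{2m-1})<m<\kappa(B_{2m})\leq m+\tfrac12 .
\]
Suppose that $ma_\pm\equiv u_\pm$ modulo one, with $|u_\pm|\leq2/5$. Apart from $m$, the only possible critical values in $[m-\frac12,m+\frac12]$ are $m+u_+L_+$ and $m-u_-L_-$. One of them lies on each side of $m$, so
\begin{equation}\label{signs}
u_+u_->0.
\end{equation}

Suppose that $a_-=\vartheta a_+$ with $0<\vartheta<1$; the opposite case is symmetric. The points $(ma_+,ma_-)$ move along the ray $(s,\vartheta s)$, with steps less than $1/100$ in $s$. If $\vartheta=1/2$, a point with $s$ near $7/10$ violates \eqref{signs}. Otherwise there is an integer $j\geq1$ with $1/10\leq\|j\vartheta\|\leq7/20$. Then a point with $s$ near one of $j\pm1/40$ violates \eqref{signs}.

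Thus $a_+=a_-=a$. By \eqref{signs}, $ma$ is never an integer. The remaining assertions follow from the list of critical values above.
\end{proof}

\section{Almost closed orbits}\label{sec:almost}

In this section $m$ is a positive integer for which $\epsilon=\|ma\|$ is smaller than a suitable absolute constant. Let $\tau=1/10$, and let $\pi:M\to S^3\subset\R^4$ be the projection. We measure distances on $M$ through the embedding
\[
\iota(x)=\big(\pi(x),\pi(\phi^\tau x)\big)\in\R^4\times\R^4,
\]
which is uniformly bi-Lipschitz by \eqref{H}.

\subsection{Almost periodic points}

\begin{pro}\label{dense}
For every $x\in M$ there is $x'\in M$ such that both $x'$ and $\phi^m(x')$ lie within $C\epsilon^{1/4}$ of $x$.
\end{pro}

\begin{proof}
Let $\Omega_{q,q'}$ be the space of paths from $q$ to $q'$, and let $\Phi(q,q')$ be the critical value of $\ell$ for a generator of $H_{4m}(\Omega_{q,q'};\Q)$. Paths with $\ell\leq s$ and $\ell\leq s'$, concatenated with time slots proportional to $s$ and $s'$, give a path with $\ell\leq s+s'$. Hence $\Phi$ is continuous and $\Phi(q,q')\leq\Phi(q,q)+d(q,q')$. We first show that
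\begin{equation}\label{Phi}
|\Phi(q,q')-m-d(q,q')|\leq2\epsilon.
\end{equation}
We represent nonzero multiples of rational classes by smooth families of paths over closed oriented manifolds.

Restrict a family representing $B_{2m}$ to the loops based at a regular value $q$ of the evaluation map. The result represents a nonzero multiple of $e_3\cap B_{2m}=\pm A_{2m}$. So $\Phi(q,q)\leq\kappa(B_{2m})$ for all $q$, by continuity. With \eqref{gap}, this gives the upper bound in \eqref{Phi}.

For the lower bound, let $\Gamma:Z\times[0,1]\to S^3$ represent a nonzero class in $H_{4m}(\Omega_{q,q'};\Q)$. Take a $3$-form $\omega$ of integral one, supported in a small ball near $q$ which misses $q$ and $q'$. Integrating $\omega$ along paths defines a $2$-form on the space of paths starting at $q$. Its restriction to each $\Omega_{q,q''}$ is closed and represents $\pm e_2$. Let $\zeta$ be its pull-back under the map which sends $(z,t)$ to the initial segment $\Gamma(z,\cdot)|_{[0,t]}$, rescaled to $[0,1]$. Then $d\zeta=\Gamma^*\omega$, and Stokes' theorem gives
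\[
2m\int_{Z\times[0,1]}\Gamma^*\omega\wedge\zeta^{2m-1}=\pm\int_{Z\times\{1\}}\zeta^{2m}\neq0.
\]
So $\zeta^{2m-1}$ has nonzero integral over $\Gamma^{-1}(q'')$ for some regular value $q''$ in the ball.

The corresponding initial segments, closed up by a short path, represent a nonzero multiple of $A_{2m-1}$. One of them therefore has $\ell\geq\kappa(A_{2m-1})-d(q'',q)$. By the Cauchy--Schwarz inequality, $\ell$ of a path is at least the sum of the values of $\ell$ on its two rescaled pieces. Thus some path of the family has
\[
\ell\geq\kappa(A_{2m-1})-d(q'',q)+d(q'',q').
\]
Letting the ball tend to $q$ completes the proof of \eqref{Phi}.

Now let $(q_0,q_1)=\iota(x)$, and let $(q,q')$ minimize
\[
\Phi(q,q')-d(q,q')+|q-q_0|^2+|q'-q_1|^2.
\]
By \eqref{Phi}, $(q,q')$ is within $2\sqrt\epsilon$ of $(q_0,q_1)$. Let $w,w'$ be the unit tangent vectors at the ends of the shortest geodesic from $q$ to $q'$. Let $g_s$ be the flow of a vector field equal to $-w$ at $q$ and to $w'$ at $q'$. With $\Phi_0=\Phi(q,q')$, minimality gives
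\begin{equation}\label{lowerder}
\Phi(g_sq,g_sq')\geq\Phi_0+(2-C\sqrt\epsilon)s+o(s),\qquad s\downarrow0.
\end{equation}

On each sublevel set of $\Omega_{q,q'}$ we have $\ell(g_s\gamma)=\ell(\gamma)+s\ell'(\gamma)+O(s^2)$ uniformly, with $\ell'$ continuous and bounded. For a geodesic with initial and final unit covectors $p,p'$, the first variation formula gives $\ell'=p(w)+p'(w')$.

Let $b$ be any number larger than the maximum of $\ell'$ on the compact set of geodesics of length $\Phi_0$. By the deformation lemma there is $b'>0$ such that, for all small $s$, the generator is represented in
\[
\{\ell'<b,\ \ell<\Phi_0+s^2\}\cup\{\ell<\Phi_0-b'\}.
\]
Applying $g_s$ gives $\Phi(g_sq,g_sq')\leq\Phi_0+bs+O(s^2)$. By \eqref{lowerder}, some geodesic of length $\Phi_0$ therefore has $p(w)+p'(w')\geq2-C\sqrt\epsilon$.

Both terms are at most one, and the fibers of $M$ are uniformly convex. So $p$ and $p'$ are within $C\epsilon^{1/4}$ of the covectors dual to $w$ and $w'$, and hence of $x$ and $\phi^\tau x$. Finally, $p'=\phi^{\Phi_0}(p)$ and $|\Phi_0-m-\tau|\leq C\sqrt\epsilon$. We take $x'=p$.
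\end{proof}

\subsection{Pseudo-orbits leaving the middle orbit}
A \textit{closed pseudo-orbit} is a map $\xi:\R/T\Z\to M$ made of finitely many Reeb segments. Its \textit{defect} is the sum of the lengths of its jumps.

\begin{pro}\label{pseudo}
There is an absolute constant $C_1$ with the following property. Let $C_1\sqrt\epsilon\leq\rho\leq1$. Let $W\subset M$ contain $c_0$ and have distance at least $10\rho$ from $c_+$ and $c_-$. Then there is a closed pseudo-orbit $\xi$ of defect at most $C\epsilon/\rho$, with $|T-m|\leq m/10$ and
\begin{equation}\label{mean}
\frac\rho2\leq\frac1T\int_0^T\dist(\xi(t),W)\,dt\leq3\rho.
\end{equation}
\end{pro}

\begin{proof}
Replace $\Lambda^{m+1}$ by the space of geodesic polygons $(q_i)_{i\in\Z/n\Z}$, where $n$ is a very large multiple of $10m$. Put $h=m/n$. We use the $C^{1,1}$ function and the Riemannian metric
\[
E=\frac{\ell^2}{2m}=\frac1{2h}\sum_id(q_i,q_{i+1})^2,\qquad\|\dot q\|^2=h\sum_i|\dot q_i|^2.
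\]
Let $p_i^-$ and $p_i^+$ be the incoming and outgoing momenta at $q_i$, when each side is traversed in time $h$. Then $\partial E/\partial q_i=p_i^--p_i^+$, so
\begin{equation}\label{jumps}
\sum_i|p_i^--p_i^+|\leq\sqrt m\,\|\nabla E\|.
\end{equation}

We claim that a gradient line joins $S^1c_0^m$, in one direction or the other, to another critical circle in $\{|\ell-m|\leq1/4\}$. Suppose not. Then $S^1c_0^m$ is open and closed in the union of all complete gradient lines in this region. By additivity of the Conley index \cite{Co78}, $C_*(c_0^m)$ is a direct summand of $H_*(\Lambda^{m+1/4},\Lambda^{m-1/4};\Q)$. It has dimension four and lies in degrees $4m$ and $4m+1$. By \eqref{gap}, $B_{2m}$ contributes a further class in degree $4m+3$. This contradicts \eqref{S2}, which bounds the dimension by four.

The other end of this line is an iterate of $c_+$ or $c_-$. By Proposition~\ref{periods}, $E$ varies by at most $3\epsilon$ along it. The function
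\[
\Theta(q)=\frac1n\sum_i\dist\big((q_i,q_{i+\tau/h}),\iota(W)\big)
\]
is Lipschitz with constant $2/\sqrt m$. It vanishes on $S^1c_0^m$ and is at least $10\rho-C\epsilon$ at the other end. So the line contains an arc of length at least $\rho\sqrt m/2$ on which $\rho\leq\Theta\leq2\rho$. At some point of this arc, $\sqrt m\,\|\nabla E\|\leq6\epsilon/\rho$.

Consider the polygon at this point. The quadratic mean of the speeds of its sides is $\ell/m=1+O(\epsilon)$. By \eqref{jumps}, all these speeds are $1+O(\epsilon/\rho)$. Parametrized by arc length, the sides form a closed pseudo-orbit of defect $O(\epsilon/\rho)$, with $T/m=1+O(\epsilon/\rho)$. Its mean distance from $W$ is $\Theta+O(\epsilon/\rho+h)$. This gives the assertion if $C_1$ and $n$ are large.
\end{proof}

\section{Multiplicity of closed Reeb orbits}\label{sec:proofs}

\subsection{Return maps}
Identify $M$ with $Y$ by radial projection and the map $u$ of Theorem~\ref{normal}. For $x\in Y$, let $\Sigma_x$ be the image of a ball of fixed small radius in $\ker\alpha_0(x)\cong\R^4$ under the exponential map of a circle-invariant metric. Let $P_x$ be the first return map of the Reeb flow to $\Sigma_x$, written in this chart and defined on a smaller fixed ball. The return times are close to one.

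For the field $R_0$ these maps are the identity. Hence $P_x(z)-z$ and its derivatives up to order two in $(x,z)$ are bounded by $C\delta$. Return maps to different sections are conjugate by holonomy. So, if the orbit of $x'$ meets $\Sigma_x$ at a point $z$ near $0$ at a time in $[-2,2]$, then
\begin{equation}\label{holonomy}
C^{-1}|P_{x'}(0)|\leq|P_x(z)-z|\leq C|P_{x'}(0)|.
\end{equation}

We need an estimate for periodic sequences.

\begin{pro}\label{green}
Let $K\geq1$, and let $D=e^{G/m}$ be a $4\times4$ matrix with $\|D-I\|\leq K/m$. Suppose that every eigenvalue $\lambda$ of $G$ has $|\im\lambda|\leq1/2$. If $j\leq2m$ and $(w_i)_{i\in\Z/j\Z}$ has mean zero, then
\[
\max_i|w_i|\leq CK^3\sum_i|w_{i+1}-Dw_i|.
\]
\end{pro}

\begin{proof}
First consider the scalar equation $w_{i+1}-bw_i=g_i$ with $b=e^{\lambda/m}$. Put $\mu=j\lambda/m$, so that $|\im\mu|\leq1$. If $|\mu|\leq1/10$, then, since the mean is zero,
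\[
\max|w_i|\leq\sum|w_{i+1}-w_i|\leq\sum|g_i|+\tfrac15\max|w_i|.
\]
If $|\mu|>1/10$, then $\max(1,|e^\mu|)\leq C|1-e^\mu|$, and $(1-e^\mu)w_i=\sum_{l=0}^{j-1}b^lg_{i-1-l}$. In both cases $\max|w_i|\leq C\sum|g_i|$.

In general, make $D$ triangular by a unitary change of basis. Its off-diagonal entries are at most $K/m$. Each of the three steps of back substitution therefore costs a factor $CK$.
\end{proof}

\subsection{A lower bound for $\|ma\|$}
Both theorems follow from the next estimate.

\begin{thm}\label{bound}
There is an absolute constant $K_0$ such that, under \eqref{H}, every integer $m$ with $ma\geq1/2$ satisfies
\[
\|ma\|>\big(K_0(1+m\delta)\big)^{-100}.
\]
\end{thm}

\begin{proof}
Put $K=K_0(1+m\delta)$ and $\rho=K^{-20}$, and suppose that $\epsilon=\|ma\|\leq K^{-100}$. The constants $C$ below do not depend on $K_0$, which we take large compared with all of them. Define
\[
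D_x=DP_x(0),\qquad G_x=m\log D_x,\qquad V=\{x\in M\mid m|P_x(0)|\leq\rho\}.
\]
The set $V$ contains the three closed orbits. We have $\|P_x-\mathrm{id}\|_{C^2}\leq K/m$ and $\|G_x\|\leq K$. The function $m|P_x(0)|$ is $K$-Lipschitz in $x$, and so is $G_x$ in local orthonormal frames. For $x\in V$, write
\begin{equation}\label{taylor}
P_x(z)=D_xz+Q(z),\qquad|Q(z)|\leq\frac{\rho+K|z|^2}m,\qquad\|DQ(z)\|\leq\frac{K|z|}m.
\end{equation}

We use the Ostrowski--Elsner bound \cite[Chapter~VIII]{Bh97} in the following form. If two $4\times4$ matrices of norm at most $CK$ differ by at most $K^{-4}$, then their eigenvalues can be matched with error at most $CK^{-1/4}<1/100$.

\begin{step}\label{step1}
If $x\in V$, then $G_x$ has no eigenvalue $\lambda$ with $1/2\leq|\im\lambda|\leq1$.
\end{step}

Suppose that there is such a $\lambda$. We omit the subscript $x$ and distinguish two cases.

\smallskip
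\textit{Case 1: all eigenvalues of $G$ have real part in $[-1,1]$.}
A unitary triangular form of $G$ shows that $\|D^i\|\leq CK^3$ for $0\leq i\leq2m$. Let $r=K^{-12}$. If $|z'|\leq2r$, then induction with \eqref{taylor} gives
\begin{equation}\label{linear}
|P^iz'|\leq CK^{-9},\qquad|P^iz'-D^iz'|\leq CK^{-14}\qquad(0\leq i\leq2m).
\end{equation}
Let $l$ be a complex linear form of norm one with $l\circ G=\lambda l$. Choose a real vector $z$ with $|z|=r$ and $|l(z)|\geq r/2$.

Apply Proposition~\ref{dense} at the point $z\in\Sigma_x$, and slide the two resulting points along the flow to $\Sigma_x$. We obtain $z'$ and an integer $j\in[0.9m,1.1m]$ such that $z'$ and $P^jz'$ are both within $CK^{-25}$ of $z$. By \eqref{linear},
\[
|e^{j\lambda/m}-1|\,|l(z')|=|l(D^jz'-z')|\leq CK^{-14}.
\]
So $|e^{j\lambda/m}-1|\leq CK^{-2}$. This is impossible, because $0.45\leq|\im(j\lambda/m)|\leq1.1$.

\smallskip
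\textit{Case 2: some eigenvalue of $G$ has real part outside $[-1,1]$.}
The map $P$ preserves $d\beta|_{\Sigma_x}$, and $|P(0)|\leq\rho/m$. So $D$ is within $C\rho/m$ of a matrix which is symplectic for the value of this form at $0$, and $G$ is within $C\rho$ of a Hamiltonian matrix $G'$.

The matrix $G'$ has an eigenvalue with $|\re|\geq0.9$ and one with $|\im|\geq0.4$. Its spectrum is invariant under conjugation and change of sign. It is therefore a complex quadruple, or a real pair together with an imaginary pair. In both cases all four eigenvalues have modulus at least $0.4$.

It follows that the eigenvalues of $m(D-I)$ have modulus at least $1/4$, so its inverse has norm at most $CK^3$. By \eqref{taylor}, $z\mapsto-(D-I)^{-1}Q(z)$ is a contraction of the ball of radius $K^{-16}$. Its fixed point $z_*$ lies on a simple closed orbit, and $\|m\log DP(z_*)-G\|\leq CK^{-15}$. This orbit is non-degenerate and has a multiplier off the unit circle, contrary to Proposition~\ref{three}(ii). This completes Step~\ref{step1}.

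\medskip
Let $W$ be the set of points which can be joined to $c_0$ by a finite chain of points of $V$, with consecutive distances at most $10\rho$.

\begin{step}\label{step2}
For $x\in W$, all eigenvalues of $G_x$ have $|\im\lambda|<1/2$. The distance from $W$ to $c_\pm$ is at least $10\rho$.
\end{step}

Let $\sigma(x)$ be the largest imaginary part of an eigenvalue of $G_x$. It vanishes on $c_0$ by Proposition~\ref{three}(i). It changes by less than $1/100$ between consecutive points of a chain, and it avoids $[1/2,1]$ by Step~\ref{step1}. So $\sigma<1/2$ on $W$.

By Propositions~\ref{clean}(i) and~\ref{periods}, $|\hat\mu(c_\pm)-4|\geq3a$. Then \eqref{angle} gives $\theta(c_\pm)\geq4a$, and hence $\sigma\geq4ma\geq2$ on $c_\pm$. These orbits therefore lie in $V\setminus W$. The distance bound follows from the definition of $W$.

\begin{step}\label{step3}
The pseudo-orbit given by Proposition~\ref{pseudo} is contained in $W$.
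\end{step}

Proposition~\ref{pseudo} applies by Step~\ref{step2}. The resulting pseudo-orbit $\xi$ has defect $J\leq CK^{-80}$. By \eqref{mean}, it passes within $4\rho$ of a point $x\in W$. We write $P=P_x$ and $D=D_x$.

Starting there, and as long as $\xi$ stays in a fixed thin tube around the circle fiber through $x$, cut it into consecutive turns $\xi_i$ of duration close to one. Let $J_i$ be the defect on $\xi_i$, including its endpoints. Each $\xi_i$ stays within $CJ_i$ of the flow line from a point $z_i\in\Sigma_x$ to $P(z_i)$, and
\begin{equation}\label{recursion}
z_{i+1}=P(z_i)+e_i,\qquad\sum|e_i|\leq CJ,\qquad|z_0|\leq C\rho.
\end{equation}

\begin{claim}
The pseudo-orbit never leaves the tube, and $|z_i|\leq CK\rho$ for all $i$.
\end{claim}

For each point $x'$ of $\xi_i$, inequality \eqref{holonomy} and the Lipschitz bounds give
\[
m|P(z_i)-z_i|\leq C\big(\rho+K\dist(x',W)+KJ_i\big).
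\]
Average this over $\xi_i$, and sum over the turns in at most one period of $\xi$. By \eqref{mean} and \eqref{recursion}, we get $\sum|z_{i+1}-z_i|\leq CK\rho$. Since $K\rho$ is small, the claim follows.

We may therefore choose the turns periodically, with $j$ turns in a period and $m/2\leq j\leq2m$. Let bars denote means over a period, and put $w_i=z_i-\bar z$. Then
\[
w_{i+1}-Dw_i=Q(z_i)-\overline{Q(z)}+e_i-\bar e.
\]
By \eqref{taylor} and the claim, the norms of the right-hand sides have sum at most $CK^2\rho\max|w_i|+CJ$. Proposition~\ref{green} applies by Step~\ref{step2}, and gives
\[
\max|w_i|\leq CK^5\rho\max|w_i|+CK^3J.
\]
Hence $\max|w_i|\leq CK^3J$.

It follows that the vectors $m(P(z_i)-z_i)$ differ from each other by at most $CK^4J$. By \eqref{recursion}, their mean is $-m\bar e$, which has norm at most $CJ$. So each of them has norm at most $CK^4J$. By \eqref{holonomy}, every point $x'$ of $\xi$ satisfies
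\[
m|P_{x'}(0)|\leq CK^4J\leq\rho.
\]
Thus $\xi$ lies in $V$. It passes within $4\rho$ of $W$ and its jumps are shorter than $\rho$, so it lies in $W$. This completes Step~\ref{step3}.

The mean distance from $\xi$ to $W$ is therefore zero, which contradicts \eqref{mean}.
\end{proof}

\subsection{Proof of Theorem~\ref{four}}
Suppose that $\|f-1\|_{C^{400}}$ is small and that there are at most three simple closed orbits. Then \eqref{H} holds. By Theorem~\ref{normal}, $S$ is uniformly bounded in $C^{399}$ and $X$ in $C^{398}$. The extreme values of $S$ are $L_\pm$, so $\|S-1\|_{C^0}\leq2a$. The interpolation inequalities for $C^k$ norms and \eqref{X} give
\[
\|X-R_0\|_{C^0}\leq Ca^{1-1/399},\qquad
\delta\leq C\|X-R_0\|_{C^0}^{1-2/398}\leq Ca^{1-3/398}.
\]
Take $m=\lceil1/a\rceil$. Then $\|ma\|\leq a$ and $1+m\delta\leq Ca^{-3/398}$. Theorem~\ref{bound} yields
\[
a\geq C^{-1}a^{300/398}.
\]
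So $a$ is bounded below by a positive absolute constant. But $L_+=1/(1-a)$ tends to one as $\|f-1\|_{C^{400}}\to0$. This is a contradiction if $\varepsilon_0$ is small enough. \qed

\subsection{Proof of Theorem~\ref{arith}}
The hypothesis is \eqref{H}. Theorem~\ref{normal} gives exactly three orbits. By Proposition~\ref{periods}, their periods have the stated form with $a$ irrational. Since $\delta\leq1$, Theorem~\ref{bound} gives $\|ma\|>(2K_0m)^{-100}$ for all $m\geq1/(2a)$. Hence $a$ is not a Liouville number. \qed

\end{document}
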